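\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\oD}{\overline D}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Min-max minimal disks in the presence of minimal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimal spheres lying away from the boundary data do not obstruct the min-max construction of minimal disks. The main result is that a compact Riemannian manifold with strictly two-convex boundary contains a minimal disk with free boundary on each boundary component that is not aspherical. In particular, every strictly convex Riemannian ball of dimension at least three contains one. The disk has bounded Morse index, and its area obeys a sharp bound involving only the intrinsic metric of the boundary.

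We also extend the mountain pass theorem of Morse--Tompkins and Shiffman to arbitrary closed manifolds, with monotone boundary values, no homotopy assumption and a sharp area bound. The only alternative is a minimal sphere that meets a spanning disk. The key ingredient for both results is an isometric embedding into a metric on $\R^m$ which is a limit of metrics carrying strictly convex functions.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $\cN$ be a closed Riemannian manifold and let $\Gamma\subset\cN$ be a closed submanifold. A \emph{minimal disk with free boundary on $\Gamma$} is a nonconstant conformal harmonic map from the closed unit disk $\oD$ into $\cN$ that sends $\partial D$ into $\Gamma$ and meets $\Gamma$ orthogonally there. These maps are the critical points of area when the boundary curve may slide along $\Gamma$. In the basic example $\Gamma$ bounds a convex ball. Every disk can then be shrunk to a point, and solutions have to be found by min-max methods.

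The systematic study of this problem began with Courant \cite{Co}. Struwe \cite{St84} constructed a solution when $\Gamma$ is a smooth two-sphere in $\R^3$, and Gr\"uter--Jost \cite{GJ} found an embedded one inside any strictly convex body. For a general pair, Fraser \cite{Fr} proved that if $\pi_k(\cN,\Gamma)\neq0$, then there is either a minimal disk with free boundary or a minimal sphere, of index at most $k-2$. Lin--Sun--Zhou \cite{LSZ} and Laurain--Petrides \cite{LP} showed that the min-max value is the total area of finitely many disks and spheres. Gao--Zhu \cite{GZ} extended the theory to prescribed mean curvature and contact angle. Each of these Riemannian results allows the outcome to consist of spheres alone, so none of them decides whether a convex Riemannian ball contains a minimal disk with free boundary. In dimension three this was settled recently by Sarnataro--Stryker--Wang--Zhou \cite{SSWZ}. They cut the ball along stable minimal spheres found by mean curvature flow and attach cylindrical ends in the manner of Song \cite{So}. That argument depends on the spheres having codimension one.

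The fixed boundary problem meets the same obstacle. Morse--Tompkins \cite{MT} and Shiffman \cite{Sh} proved that a Jordan curve in $\R^n$ which spans two strictly minimizing disks spans a third minimal disk; see also \cite{St88}. This was extended to manifolds that contain no minimal spheres \cite{Jo,JW}. For a general manifold and two homotopic disks, \cite{LSZ} produces a collection of disks and spheres. However, the boundary values of those disks need not be monotone, an issue left open in \cite[Section 8]{LSZ}, and the collection may contain no new disk.

In this paper we prove that, in both problems and in all dimensions, a minimal sphere can replace the desired disk only if it touches $\Gamma$ or, in the fixed boundary case, a disk spanning $\Gamma$. The maximum principle excludes this when $\Gamma$ is a convex boundary.

We now give the precise statements. Let $\Gamma$ be connected and let $k\ge2$. A \emph{$k$-sweepout} of $\Gamma$ is a smooth map $\sigma:B^{k-2}\times S^2\to\Gamma$ such that $\sigma_t=\sigma(t,\cdot)$ is constant for each $t\in\partial B^{k-2}$, and such that the induced map $S^k\to\Gamma$ is not null-homotopic. For $k=2$ this is a single noncontractible sphere. Sweepouts exist exactly when $\pi_k(\Gamma)\ne0$, and we then define the \emph{width}
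\[
W_k(\Gamma)=\inf_\sigma\ \max_{t\in B^{k-2}}\area(\sigma_t).
\]
It depends only on the intrinsic metric of $\Gamma$. A boundary is \emph{strictly two-convex} if the sum of any two of its principal curvatures is positive, with the sign convention that Euclidean balls are convex.

\begin{thm}\label{T:main1}
Let $M$ be a compact Riemannian manifold of dimension $n\ge3$ with strictly two-convex boundary. Let $\Gamma$ be a component of $\partial M$ with $\pi_k(\Gamma)\ne0$ for some $k\ge2$. Then $M$ contains a minimal disk $u$ with free boundary on $\Gamma$ such that $u(D)\cap\partial M=\emptyset$ and
\begin{equation}\label{E:bounds}
\area(u)\le W_k(\Gamma),\qquad \ind(u)\le k-1 .
\end{equation}
\end{thm}

We deduce this from a statement about arbitrary pairs.

\begin{thm}\label{T:main2}
Let $\Gamma$ be a closed connected submanifold of a closed Riemannian manifold $\cN$, with $\pi_k(\Gamma)\ne0$ for some $k\ge2$. Then either there is a minimal disk with free boundary on $\Gamma$ satisfying \eqref{E:bounds}, or some minimal sphere of area at most $W_k(\Gamma)$ intersects $\Gamma$.
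\end{thm}

\begin{rem}\label{R:main}\leavevmode
\begin{enumerate}
\item Theorem \ref{T:main1} assumes nothing about the interior of $M$. If $\Gamma$ is isometric to the unit sphere $S^{n-1}$, it gives a disk of index at most $n-2$ and area at most $4\pi$. The constant $4\pi$ cannot be lowered, even among convex balls.
\item Neither the strictness of the convexity nor the hypothesis on $\pi_k(\Gamma)$ can be omitted. The examples for (1) and (2) are in Section \ref{S:discussion}.
\item Our disks may have branch points and self-intersections. For three-balls the disk of \cite{SSWZ} is embedded, which is a stronger conclusion in that respect.
\end{enumerate}
\end{rem}

For the fixed boundary problem, $\Gamma$ is a smooth Jordan curve. A disk \emph{spans} $\Gamma$ if its boundary values parametrize $\Gamma$ monotonically. It is \emph{strictly minimizing} if it is a strict local minimum of energy among such disks. Reparametrizations are factored out by a three-point condition; see Section \ref{S:notations}.

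\begin{thm}\label{T:main3}
Let $\Gamma$ be a smooth Jordan curve in a closed Riemannian manifold $\cN$. Let $v_0\ne v_1$ be minimal disks spanning $\Gamma$, with areas $A_0\le A_1$, and suppose that $v_1$ is strictly minimizing. Then $\Gamma$ spans a minimal disk $u$ for which one of the following holds:
\begin{enumerate}
\item $u$ is not strictly minimizing, and $A_1<\area(u)\le 2A_0+A_1$;
\item some minimal sphere $w$ intersects $u(\oD)$, and $\area(u)+\area(w)\le2A_0+A_1$.
\end{enumerate}
In particular, if no minimal sphere of area at most $A_0+A_1$ intersects $v_0$ or $v_1$, then $\Gamma$ spans a third minimal disk.
\end{thm}

The disks $v_0$ and $v_1$ need not be homotopic, and the bound $2A_0+A_1$ is sharp. In high codimension, general position takes care of the remaining spheres.

\begin{cor}\label{C:generic}
Let $\cN^n$ be a closed manifold with a generic metric.
\begin{enumerate}
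\item If $\Gamma$ is closed, connected and not aspherical, and $\dim\Gamma\le n-3$, then a generic embedding of $\Gamma$ in $\cN$ supports a minimal disk with free boundary.
\item If $n\ge5$, then a generic smooth Jordan curve has the following property. If it spans two strictly stable immersed minimal disks, then it spans a third minimal disk, which is not a strictly stable immersion.
\end{enumerate}
\end{cor}

\subsection*{Sketch of main ideas}
We do not try to prevent bubbling in $\cN$. We give the spheres a way to leave. To do so we embed $\cN$ isometrically in a sphere $\{|y|=r_0\}$ of $(\R^m,G)$, where $G$ has a long cylindrical region around this sphere and the function $|y|^2$ is weakly convex. After adding a small multiple $s$ of the Euclidean metric, $|y|^2$ becomes strictly convex, and there are no minimal spheres at all.

In this space a sphere attached to a disk can be pushed to the origin without increasing area, since the thread joining it to the disk has no area. This turns every sweepout of $\Gamma$ by spheres into a nontrivial family of disks, and it joins any two disks with the same boundary. The area of these families does not depend on $s$. Min-max therefore produces actual minimal disks of bounded area. By monotonicity they cannot travel far down the cylinder, and as $s\to0$ they return to $\cN$. Spheres may reappear in this limit. They now arise from conformal maps, whose necks have zero length, so they must touch the limiting disk.

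Several ingredients are borrowed. The use of convex functions to exclude harmonic spheres is classical \cite{Go}. Adding a direction with a small drift is in the spirit of Ilmanen's elliptic regularization \cite{Il}, and cylindrical ends were used to dispose of closed hypersurfaces in \cite{So,SSWZ}. Theorem \ref{T:neck} is a form of Parker's no-neck theorem \cite{Pa}, and Lemma \ref{L:conformal} follows \cite{CM,LSZ}. For the fixed boundary problem we combine the perturbed energy of Sacks--Uhlenbeck \cite{SU} with the convexity of the monotonicity constraint, which was exploited by Struwe \cite{St88}.

\subsection*{Layout of the paper}
Section \ref{S:notations} fixes notation and lists the standard facts that we use. Section \ref{S:extension} constructs the metric $G$, and Section \ref{S:neck} locates the first bubble of a sequence of conformal maps. Section \ref{S:overview} derives Theorems \ref{T:main1} and \ref{T:main2} from Fraser's theorem and two further statements, which are proved in Sections \ref{S:sweepouts} and \ref{S:compactness}. Section \ref{S:plateau} proves Theorem \ref{T:main3}. Section \ref{S:discussion} contains the proof of Corollary \ref{C:generic} and the examples. The appendix treats strictly minimizing disks.

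\section{Notations}\label{S:notations}

\begin{itemize}
\item $D_r(x)\subset\mathbf C$ is the open disk of radius $r$ about $x$, $D_r=D_r(0)$ and $D=D_1$. The outward normal of $D$ is $\nu$.
\item $E(u)=\frac12\int|\nabla u|^2$. We have $\area(u)\le E(u)$, with equality exactly when $u$ is conformal. Conformal maps may have branch points. A subscript indicates the target metric.
\item A \emph{minimal sphere} is a nonconstant harmonic map from $S^2$; it is automatically conformal. A \emph{minimal disk} is a nonconstant smooth conformal harmonic map from $\oD$.
\item For a minimal disk with free boundary, $\ind(u)$ is the index of the second variation of $E$ on vector fields along $u$ that are tangent to $\Gamma$ on $\partial D$.
\item $\|\cdot\|$ is the supremum norm.
\end{itemize}

Let $\Gamma$ be a Jordan curve in a manifold $X$, given by a smooth embedding $\gamma:\R/2\pi\mathbf Z\to X$. We denote by $\cC(X)$ the set of $u\in W^{1,2}(D,X)$ with trace $u(e^{i\theta})=\gamma(\phi(\theta))$, where $\phi:\R\to\R$ is continuous and nondecreasing, $\phi(\theta+2\pi)=\phi(\theta)+2\pi$, and $\phi$ fixes $0$, $2\pi/3$ and $4\pi/3$. A minimal disk spanning $\Gamma$ has exactly one conformal or anticonformal reparametrization in $\cC(X)$, and we always use that one. Such a disk $v$ is \emph{strictly minimizing} if $E(u)>E(v)$ for all $u\in\cC(X)\setminus\{v\}$ that are sufficiently close to $v$ in the supremum norm.

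We use the following standard facts.

\smallskip\noindent
\textbf{(F1) Compactness} (\cite[3.2, 3.6]{SU}, \cite[1.7, 1.10]{Fr}).
Let $G_j\to G$ be smoothly convergent metrics. Let $u_j$ be $G_j$-harmonic maps with images in a fixed compact set, possibly with free boundary on a fixed closed submanifold. There is $\eps_0>0$ such that, if $u_j$ has energy less than $\eps_0$ on a disk of radius $r$, then $r^l|\nabla^lu_j|\le C_l$ on the concentric disk of radius $r/2$. Isolated interior or free boundary singularities of finite energy are removable. Hence, if the energies are bounded, a subsequence converges smoothly off a finite set to a smooth harmonic map. The energy measures converge to that of the limit plus atoms of mass at least $\eps_0$ at the points of this set.

\smallskip\noindent
\textbf{(F2) Monotonicity.}
In a region of bounded geometry there are $c_0,\rho_0>0$ with the following property. Let $u$ be a nonconstant conformal harmonic map from a compact connected surface. If a ball of radius $\rho\le\rho_0$ is centered on the image of $u$ and misses the image of the boundary, then $u$ has area at least $c_0\rho^2$ in this ball. Consequently $u$ can reach only a distance $C(1+\area(u))$ from its boundary or, if the surface is closed, from any one of its points.

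\smallskip\noindent
\textbf{(F3) Maximum principle.}
For harmonic $u$ we have $\Delta(f\circ u)=\sum_i\hess f(\partial_iu,\partial_iu)$. Thus $f\circ u$ is subharmonic if $f$ is convex, or if $u$ is conformal and $\hess f$ has nonnegative trace on every two-plane. A manifold with a strictly convex function contains no minimal sphere.

\smallskip\noindent
\textbf{(F4) Boundary behavior.}
Let $u\in W^{1,2}(D,X)$ be harmonic with relatively compact image. If its trace is continuous, then $u\in C^0(\oD)$ \cite{Qi}. If its trace is constant, then $u$ is smooth on $\oD$ and hence constant \cite{Le}. If $u\in\cC(X)$ is conformal, then $u$ is smooth on $\oD$ \cite{HH}. Finally, by the Courant--Lebesgue lemma \cite{Co}, maps in $\cC(X)$ with bounded energy have equicontinuous traces.

\section{Convex extensions of closed manifolds}\label{S:extension}

The following construction is the basis of all our results. We call the resulting pair $(\R^m,G)$ a \emph{convex extension} of $\cN$ at level $\Lambda$.

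\begin{thm}\label{T:extension}
Let $(\cN,g)$ be closed and let $\Lambda>0$. There are a smooth metric $G$ on some $\R^m$, Euclidean outside a compact set, and an isometric embedding $\cN\subset(\R^m,G)$ with image in a sphere $\{|y|=r_0\}$, with the following properties.
\begin{enumerate}
\item For $0<s\le1$, the function $|y|^2$ is strictly convex for $G_s=(1-s)G+sG_{\mathrm{euc}}$.
\item If $u$ maps a surface into $\cN$ and $0\le\lambda\le1$, then $\area_G(\lambda u)\le\area_G(u)$.
\item Let $u$ be a minimal disk in $(\R^m,G)$ with boundary in $\cN$, or a minimal sphere in $(\R^m,G)$ that meets $\cN$. If $\area(u)\le\Lambda$, then $u$ lies in $\cN$.
\item There is a retraction $\pi$ of a neighborhood $U$ of $\cN$ onto $\cN$ such that $E(\pi\circ u)\le E_G(u)$ for all $u\in W^{1,2}(D,U)$ with trace in $\cN$. Equality holds only if $u$ takes values in $\cN$.
\end{enumerate}
\end{thm}

\begin{proof}
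\textbf{A model neighborhood.}
Embed $\cN$ smoothly in $S^{m-1}$ with codimension $q\ge2$. Equip the normal bundle $\mathcal V$ with a fiber norm $\rho$ and a compatible connection. Fix a smooth nondecreasing function $\varphi$ with $\varphi(\rho)=\rho$ near $0$ and $\varphi$ constant for $\rho\ge1$. Give each fiber the metric $d\rho^2+\varphi(\rho)^2g_{S^{q-1}}$, give the horizontal spaces the lift of $g$, and declare the two orthogonal. Off the zero section this metric is $d\rho^2+k_\rho$, where $k_\rho$ is a nondecreasing family of metrics on the unit sphere bundle, constant for $\rho\ge1$. Hence $\rho^2$ is smooth and convex, and $\mathcal V$ is complete with bounded geometry.

Let $V=\mathcal V\times\R$, with coordinate $\ell$ on the last factor, and identify $\cN$ with the zero section at $\ell=0$. The function $f=\rho^2+\ell^2$ is convex and equals the squared distance to $\cN$. By (F2) there is $R$, depending only on $V$ and $\Lambda$, with this property: in any manifold containing an isometric copy of $\{f\le R^2\}$, a surface as in (3) stays inside $\{f<R^2\}$.

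\textbf{The metric.}
Identify $\mathcal V$ with a tubular neighborhood of $\cN$ in $S^{m-1}$. Choose a metric $h$ on $S^{m-1}$ that agrees with the metric of $\mathcal V$ on $\{\rho\le R+1\}$, and let $h_0$ be the unit round metric. Choose $r_1$ small and $r_2$ large so that
\[
r_1^2h_0<h<r_2^2h_0,\qquad r_2-r_1>2R+2 .
\]
Let $b:(0,\infty)\to[0,1]$ be smooth with compact support, equal to $1$ exactly on $[r_1,r_2]$, nondecreasing before this interval and nonincreasing after it. In polar coordinates on $\R^m$ put
\[
G=dr^2+g_r,\qquad g_r=b(r)\,h+(1-b(r))\,r^2h_0 .
\]
This metric is Euclidean near $0$ and near infinity, and
\begin{equation}\label{E:increasing}
\partial_rg_r=b'(r)\,(h-r^2h_0)+2(1-b(r))\,r\,h_0\ge0 .
\end{equation}
Let $r_0=(r_1+r_2)/2$. The map $(\xi,\ell)\mapsto(r_0+\ell)\xi$ embeds $\{f\le R^2\}$ isometrically in $(\R^m,G)$ and sends $\cN$ into $\{|y|=r_0\}$.

\textbf{Verification.}
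We have $G_s=dr^2+(1-s)g_r+sr^2h_0$. Therefore
\[
\hess_{G_s}(r^2)=2\,dr^2+(1-s)\,r\,\partial_rg_r+2sr^2h_0 ,
\]
which gives (1) away from the origin, and $G_s$ is Euclidean near the origin. Property (2) follows from \eqref{E:increasing}. A surface $u$ as in (3) stays in $\{f<R^2\}$, so $f\circ u$ is nonnegative and subharmonic. For a disk it vanishes on the boundary. For a sphere it is constant and vanishes somewhere. In both cases $f\circ u\equiv0$.

For (4) take $U=\{f<R^2\}$ and the bundle projection $\pi:V\to\cN$, which is a Riemannian submersion. Equality of the energies means that $du$ is horizontal almost everywhere. Then $f\circ u$ has zero gradient and zero trace.
\end{proof}

\section{Location of the first bubble}\label{S:neck}

The next statement is part of the no-neck property of harmonic maps \cite{Pa}. Since our target metrics vary, we include a short proof for conformal maps.

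\begin{thm}\label{T:neck}
Let $G_j\to G$ smoothly on a manifold $X$. Let $u_j:D\to(X,G_j)$ be conformal harmonic maps with bounded energy and images in a fixed compact set. Suppose that $u_j$ converges smoothly on compact subsets of $D\setminus\{0\}$ to a harmonic map $u:D\to(X,G)$, and that the energy measures develop an atom of mass $\fm>0$ at $0$. Then $(X,G)$ contains a minimal sphere of area at most $\fm$ passing through $u(0)$.
\end{thm}

\begin{proof}
Fix a small $\eps_1\le\eps_0/2$, depending only on the geometry near the compact set. We argue by induction on $\lfloor\fm/\eps_1\rfloor$. The initial cases are vacuous, since $\fm\ge\eps_0$ by (F1).

Choose $\delta$ so that $u$ has energy less than $\eps_1$ on $D_\delta$. Let $r_j$ be the least radius for which $u_j$ has energy $\fm-\eps_1$ on some disk $D_{r_j}(x_j)\subset D_\delta$. Then $r_j\to0$ and $x_j\to0$. For large $j$,
\begin{equation}\label{E:neckenergy}
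E\big(u_j|_{D_\delta\setminus D_{r_j}(x_j)}\big)<2\eps_1 .
\end{equation}
By (F1), a subsequence of $w_j(z)=u_j(x_j+r_jz)$ converges smoothly off a finite set $S\subset\oD$ to a harmonic map $w:\mathbf C\cup\{\infty\}\to X$ with $E(w)\le\fm$. By the minimality of $r_j$, each atom in $S$ has mass at most $\fm-\eps_1$.

We claim that the points $p=u(0)$ and $q=w(\infty)$ coincide. Suppose not. Take $R$ large and then $j$ large. The two boundary circles of the annulus $\Omega=\oD_{1/R}(x_j)\setminus D_{Rr_j}(x_j)$ are mapped into arbitrarily small balls about $p$ and $q$. By \eqref{E:neckenergy} and (F2), every point of $u_j(\Omega)$ is within $C\sqrt{\eps_1}$ of $u_j(\partial\Omega)$. Since $\Omega$ is connected, $u_j(\Omega)\cup\{p,q\}$ has diameter at most $C'\sqrt{\eps_1}$.

Choose normal coordinates $(y_1,y')$ for $G$ centered at the midpoint of $p$ and $q$, with $p=(d,0)$ and $q=(-d,0)$. The Euclidean Hessian of $f=2|y'|^2-y_1^2$ has trace at least $2$ on every two-plane. If $\eps_1$ was chosen small, the $G_j$-Hessian of $f$ therefore has positive trace on two-planes along $u_j(\Omega)$. So $f\circ u_j$ is subharmonic on $\Omega$, and it is negative on $\partial\Omega$. But $y_1\circ u_j$ vanishes somewhere in $\Omega$, and there $f\circ u_j\ge0$. This contradiction proves the claim.

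If $w$ is nonconstant, it is the required sphere. Otherwise $w\equiv u(0)$. Then $S\ne\emptyset$, because $w_j$ has energy $\fm-\eps_1>0$ on $D$. The induction hypothesis, applied to $w_j$ near a point of $S$, gives a minimal sphere through $u(0)$ of area at most $\fm-\eps_1$.
\end{proof}

\section{Overview of the variational approach}\label{S:overview}

Let $P$ be a closed ball of dimension $d\ge1$. A \emph{$d$-parameter family} is a continuous map $\Phi$ from $P$ to the space of smooth maps $(\oD,\partial D)\to(X,\Gamma)$ that sends $\partial P$ to constant maps. Collapsing the circles over $\partial P$ turns $P\times\partial D$ into $S^{d+1}$, so the boundary values of $\Phi$ define a map $\partial\Phi:S^{d+1}\to\Gamma$. We call $\Phi$ \emph{essential} if $\partial\Phi$ is not null-homotopic. An essential family represents a nonzero element of $\pi_{d+2}(X,\Gamma)$ and cannot be deformed to a family of constant maps.

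The first ingredient converts sweepouts of $\Gamma$ into families of disks. It is proved in Section \ref{S:sweepouts}.

\begin{thm}\label{T:sweepout}
Let $(\cN,\Gamma)$ and $k$ be as in Theorem \ref{T:main2}, and let $(\R^m,G)$ be a convex extension of $\cN$. For every $\delta>0$ there is an essential $(k-1)$-parameter family $\Phi$ in $(\R^m,\Gamma)$ with $\max_PE_G(\Phi)\le W_k(\Gamma)+\delta$.
\end{thm}

The second ingredient is Fraser's existence theorem.

\begin{thm}[\cite{Fr}]\label{T:fraser}
Let $\Gamma$ be a closed submanifold of a closed Riemannian manifold $X$, and let $\Phi$ be an essential $d$-parameter family. Then $X$ contains a minimal disk with free boundary on $\Gamma$ or a minimal sphere, with index at most $d$ and area at most $\max_PE(\Phi)$.
\end{thm}

The area bound comes with the construction in \cite{Fr}. The solution is a limit, or a bubble, of critical points of the $\alpha$-energy whose level does not exceed the maximum of that energy on $\Phi$, and this maximum tends to $\max_PE(\Phi)$ as $\alpha\to1$. Without the index estimate, the bound also follows from the energy identity of \cite{LP,LSZ}.

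The last ingredient is proved in Section \ref{S:compactness}.

\begin{thm}\label{T:compactness}
Let $G_j\to G$ smoothly on a manifold $X$, and let $\Gamma\subset X$ be a closed submanifold. Let $u_j$ be minimal disks in $(X,G_j)$ with free boundary on $\Gamma$ and images in a fixed compact set. Suppose that $\limsup_j\area(u_j)\le A<\infty$. Then $(X,G)$ contains one of the following:
\begin{enumerate}
\item a minimal disk $u$ with free boundary on $\Gamma$ such that $\area(u)\le A$ and $\ind(u)\le\liminf_j\ind(u_j)$;
\item a minimal sphere of area at most $A$ that intersects $\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:main2}]
Write $W=W_k(\Gamma)$ and take a convex extension at level $\Lambda=W+1$. Let $s_j\to0$ be positive. By Theorem \ref{T:sweepout} there are essential $(k-1)$-parameter families $\Phi_j$ with $\max E_{G_{s_j}}(\Phi_j)\le W+o(1)$.

Identify opposite faces of a large cube containing the image of $\Phi_j$, and apply Theorem \ref{T:fraser} to the resulting torus with the metric $G_{s_j}$. We obtain a disk or a sphere $u_j$ of index at most $k-1$ and area at most $W+o(1)$. If the cube is large enough, (F2) shows that $u_j$ either misses its faces or is a sphere lying in the flat part of the torus. The latter is impossible, so $u_j$ is a surface in $(\R^m,G_{s_j})$. By Theorem \ref{T:extension}(1) and (F3), it is a disk and $|u_j|\le r_0$.

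Theorem \ref{T:compactness} now gives, in $(\R^m,G)$, either a disk with free boundary satisfying \eqref{E:bounds} or a minimal sphere of area at most $W$ meeting $\Gamma$. By Theorem \ref{T:extension}(3) this surface lies in $\cN$. In the case of a disk, restricting to variations inside $\cN$ does not increase the index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
Near $\partial M$ write the metric as $dt^2+g_t$, where $t=-\dist(\cdot,\partial M)$. Extend $g_t$ smoothly to all $t\ge0$, so that it is independent of $t$ for $t\ge1$. For some $\delta>0$ the level sets with $|t|\le\delta$ are strictly two-convex. Replace $g_t$ by $e^{2\psi(t)}g_t$, where $\psi=0$ for $t\le0$, $\psi'\ge0$, and $\psi'$ is a large constant for $t\ge\delta$. This adds $\psi'$ to each principal curvature. We obtain a complete extension of $M$ with bounded geometry, in which the level sets with $t\ge-\delta$ are strictly two-convex with bounded principal curvatures $\kappa_i$.

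The Hessian of $f=e^{\lambda t}$ has eigenvalues $\lambda^2f$ and $\lambda\kappa_if$. For $\lambda$ large it therefore has positive trace on every two-plane in $\{t\ge-\delta\}$. By (F3) and the strong maximum principle, if $u$ is a nonconstant conformal harmonic map from a connected surface, then
\begin{equation}\label{E:nomax}
t\circ u\ \text{ has no interior local maximum with value}\ \ge0 .
\end{equation}
Indeed, near such a point $f\circ u$ would be constant, so $du$ would vanish on an open set.

Let $\cN$ be a closed manifold containing $\{t\le R\}$ isometrically, obtained by doubling a larger region. By (F2) we may choose $R$ so that both kinds of surface in Theorem \ref{T:main2} stay in $\{t<R\}$. Here we use that $W_k(\Gamma)$ does not depend on $R$. By \eqref{E:nomax} no such sphere meets $\Gamma$, so we get a disk satisfying \eqref{E:bounds}. By \eqref{E:nomax} again, $t\circ u<0$ in $D$.
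\end{proof}

\section{Conformal parametrization and sweepouts}\label{S:sweepouts}

The families that we construct have controlled area. The following lemma turns this into control of energy; compare \cite[Appendix D]{CM} and \cite[Section 5]{LSZ}.

\begin{lemma}\label{L:conformal}
Let $p\mapsto u_p$ be a continuous map from a compact set to $C^\infty(\oD,\R^m)$, and let $\delta>0$. There is a continuous family of orientation-preserving diffeomorphisms $f_p$ of $\oD$, fixing the cube roots of unity, such that $E_G(u_p\circ f_p)\le\area_G(u_p)+\delta$. If $u_p$ is conformal, then $f_p$ is the identity.
\end{lemma}

\begin{proof}
For $\kappa>0$ let $g_p=u_p^*G+\kappa|dz|^2$. Let $f_p:(\oD,|dz|^2)\to(\oD,g_p)$ be the conformal diffeomorphism that fixes the three points. It depends continuously on $p$ in $C^\infty$ by \cite{ES}, and it is the identity when $u_p$ is conformal. Since $u_p^*G\le g_p$,
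\[
E_G(u_p\circ f_p)\le E_{g_p}(f_p)=\area(D,g_p)\le\area_G(u_p)+C\sqrt\kappa
\]
for $\kappa\le1$, with $C$ independent of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sweepout}]
Choose a $k$-sweepout with $\area(\sigma_t)\le W_k(\Gamma)+\delta/2$ for all $t$. After a radial change of the parameter, we may assume that $\sigma_t$ is a constant map for $|t|\ge1/2$. Let $\chi:\oD\to S^2$ be a smooth map that sends $D_{1/2}$ diffeomorphically onto the complement of a point $\infty$ and sends the rest of $\oD$ to $\infty$. Put $\hat\sigma_t=\sigma_t\circ\chi$ and $p_t=\sigma_t(\infty)$.

Take smooth functions $\eta:\oD\to[0,1]$ and $\beta:B^{k-2}\to[0,1]$, each equal to $1$ on the concentric ball of radius $1/2$ and to $0$ on the boundary. For $k=2$ take $\beta=1$. On $P=B^{k-2}\times[0,3]$ define
\[
\Phi(t,\tau)(z)=
\begin{cases}
\hat\sigma_t(\tau z), & 0\le\tau\le1,\\
\big(1-(\tau-1)\beta(t)\eta(z)\big)\,\hat\sigma_t(z), & 1\le\tau\le2,\\
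\big(1-(3-\tau)\beta(t)\eta(z)\big)\,p_t, & 2\le\tau\le3 .
\end{cases}
\]
In the first stage a disk grows inside $\Gamma$ until it covers the sphere $\sigma_t$. In the second stage this sphere is pushed to the origin, and in the third the remaining thread is retracted. The formulas agree at $\tau=2$, because $\hat\sigma_t(z)\ne p_t$ implies $\beta(t)\eta(z)=1$. Each map sends $\partial D$ into $\Gamma$, and the maps over $\partial P$ are constant.

In the first stage the area is at most $\area(\sigma_t)$. In the second, the restriction to $D_{1/2}$ is a dilation of $\hat\sigma_t$ and the rest of the disk goes into a ray, so Theorem \ref{T:extension}(2) gives the same bound. In the third stage the area is zero.

The boundary values are $\sigma_t\big(\chi(\min\{\tau,1\}e^{i\theta})\big)$. Thus $\partial\Phi$ is the map $S^k\to\Gamma$ induced by $\sigma$, precomposed with a self-map of $S^k$ of degree $\pm1$. Hence $\Phi$ is essential. Finally apply Lemma \ref{L:conformal} with $\delta/2$. This does not change the homotopy class of $\partial\Phi$, because the orientation-preserving circle homeomorphisms fixing three points form a convex set when lifted to $\R$.
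\end{proof}

\section{Compactness of free boundary minimal disks}\label{S:compactness}

\begin{proof}[Proof of Theorem \ref{T:compactness}]
Pass to a subsequence along which $\ind(u_j)$ tends to its lower limit, and let $\mu_j=\max_{\oD}|\nabla u_j|$.

\textbf{A lower bound for $\mu_j$.}
Suppose that $\mu_j\to0$ along a subsequence. The images then shrink, after passing to a further subsequence, to a point of $\Gamma$. Choose coordinates centered there in which $\Gamma$ is linear, and let $Y$ be the position vector field. It is tangent to $\Gamma$, and $\nabla Y=\mathrm{Id}+O(|y|)$. For large $j$ we get
\[
0=\int_{\partial D}\langle\partial_\nu u_j,Y\rangle=\int_D\sum_i\langle\nabla_{\partial_iu_j}Y,\partial_iu_j\rangle\ge\frac12\int_D|\nabla u_j|^2 ,
\]
which is absurd. So $\mu_j$ is bounded away from zero.

\textbf{Normalization.}
Applying (F1) on disks whose radius is a small multiple of $1/\mu_j$ gives $|\nabla^2u_j|\le C\mu_j^2$ on $\oD$. Hence there is $\kappa>0$, independent of $j$ and with $\kappa/\mu_j\le1$, such that $|\nabla u_j|\ge\mu_j/2$ within distance $\kappa/\mu_j$ of a maximum point. This region contains a point $z_j$ with $1-|z_j|\ge\kappa/\mu_j$. Precompose $u_j$ with a M\"obius transformation of $D$ that takes $0$ to $z_j$. This preserves area and index, and afterwards
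\begin{equation}\label{E:normalized}
|\nabla u_j|(0)\ge\kappa/2 .
\end{equation}

\textbf{The limit.}
By (F1), a subsequence converges smoothly off a finite set $S\subset\oD$ to a smooth conformal harmonic map $u$ with free boundary on $\Gamma$ and $\area(u)\le A$. If $u$ is constant, its value lies in $\Gamma$, and \eqref{E:normalized} shows that $0\in S$. Theorem \ref{T:neck} then gives alternative (2).

Suppose that $u$ is nonconstant, and consider a finite-dimensional space of admissible vector fields on which the second variation of $u$ is negative definite. The second variation is continuous in $W^{1,2}$, and points have zero capacity. Using logarithmic cutoffs, we may thus assume that these fields vanish near $S$. Transfer them to $u_j$ by parallel translation along the short geodesics of an auxiliary metric for which $\Gamma$ is totally geodesic. The new fields are admissible. By smooth convergence on their supports, the second variation of $u_j$ is negative definite on them for large $j$. This gives alternative (1).
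\end{proof}

\section{The fixed boundary problem}\label{S:plateau}

In this section we prove Theorem \ref{T:main3}. Fix a convex extension of $\cN$ at level $\Lambda=2A_0+A_1+1$, and write $\cC=\cC(\R^m)$. For $1<\alpha\le2$ and $0<s\le1$ let $\cC_\alpha=\cC\cap W^{1,2\alpha}$, with the $W^{1,2\alpha}$ topology, and put
\[
F(u)=F_{\alpha,s}(u)=\frac12\int_D\Big((1+|\nabla u|_{G_s}^2)^\alpha-1\Big)\ \ge\ E_{G_s}(u)\ \ge\ (1-s)E_G(u).
\]
The sublevel sets of $F$ in $\cC_\alpha$ are compact in the supremum norm, and $F$ is lower semicontinuous for that norm. If $u_j\to u$ uniformly and $F(u_j)\to F(u)$, then $u_j\to u$ in $W^{1,2\alpha}$. This follows from the uniform convexity of $L^{2\alpha}$, applied to the fields $(1,G_s(u_j)^{1/2}\nabla u_j)$. In the same way, weak convergence in $W^{1,2}$ together with convergence of $E_G$ implies strong convergence.

A \emph{path} is a continuous curve in $\cC_\alpha$ joining $v_1$ to $v_0$. Let $c(\alpha,s)$ be the infimum, over all paths, of the maximum of $F_{\alpha,s}$ on the path.

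\subsection{Bounds for the min-max value}

\begin{lemma}\label{L:level}
There is $\eta_0>0$ such that, as $(\alpha,s)\to(1,0)$,
\[
A_1+\eta_0\le c(\alpha,s)\le2A_0+A_1+o(1).
\]
\end{lemma}

\begin{proof}
Every path crosses each small $W^{1,2}$-sphere about $v_1$. The lower bound thus follows from Lemma \ref{L:barrier} in the appendix.

For the upper bound we construct a curve of smooth maps in $\cC$ from $v_1$ to $v_0$ with $G$-area at most $2A_0+A_1$. Write $v_i(e^{i\theta})=\gamma(\phi_i(\theta))$, and use polar coordinates $(\rho,\theta)$ on $D$. Choose smooth functions $a_1,a_2,a_3$ on $[0,1]$, locally constant near the multiples of $1/5$, as follows. The function $a_1$ increases from $0$ to $1$ on $[0,\frac15]$, the function $a_2$ does so on $[\frac15,\frac25]$, and both are constant elsewhere. The function $a_3$ is $0$ on $[0,\frac25]$, increases to $1$ on $[\frac25,\frac35]$, equals $1$ on $[\frac35,\frac45]$, and decreases to $0$ on $[\frac45,1]$. For $0\le\lambda\le1$ put
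\[
w_\lambda(\rho e^{i\theta})=
\begin{cases}
v_1\big(a_1(\rho)e^{i\theta}\big), & 0\le\rho\le\frac15,\\
\gamma\big((1-a_2(\rho))\phi_1(\theta)+a_2(\rho)\phi_0(\theta)\big), & \frac15\le\rho\le\frac25,\\
v_0\big((1-\lambda a_3(\rho))e^{i\theta}\big), & \frac25\le\rho\le1 .
\end{cases}
\]
The curve has four parts.
\begin{enumerate}
\item Join $v_1$ to $w_0$. First interpolate linearly between the radial functions $\rho$ and $a_1(\rho)$. Then use the middle formula on all of $\{\rho\ge\frac15\}$, with $\tau a_2$ in place of $a_2$ and $0\le\tau\le1$. The area remains $A_1$.
\item Follow $w_\lambda$. These maps cover $v_1$ once and a part of $v_0$ twice, so their area is at most $A_1+2A_0$. The map $w_1$ is equal to $p=v_0(0)$ on $\{\frac35\le\rho\le\frac45\}$.
\item Let $\eta(\rho)\in[0,1]$ be smooth, equal to $1$ for $\rho\le\frac35$ and to $0$ for $\rho\ge\frac45$. Follow $(1-\tau\eta)w_1$ for $0\le\tau\le1$. By Theorem \ref{T:extension}(2) the area does not exceed that of $w_1$. The last map equals $(1-\eta)p$ on $\{\rho\le\frac45\}$. Deform it there through $(1-\tau\eta)p$ to the constant $p$.
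\item The result is $v_0$ with a monotone change of the radial variable. Join it to $v_0$ by linear interpolation.
\end{enumerate}
Lemma \ref{L:conformal} turns this curve into one in $\cC$, with the same endpoints, on which $E_G\le2A_0+A_1+\delta$. The new curve is compact in $C^1$, so $F_{\alpha,s}\to E_G$ uniformly on it.
\end{proof}

\subsection{Tightening within the monotone class}

Choose an auxiliary metric on $\R^m$, Euclidean outside a compact set, for which $\gamma$ is a geodesic. For nearby points $y,y'$ let $I(\tau,y,y')$, $0\le\tau\le1$, be the short geodesic of this metric from $y$ to $y'$.

\begin{lemma}\label{L:interpolation}
There are $\delta_0,C_0>0$, independent of $\alpha$ and $s$, with the following property. Let $u,\tilde u\in\cC_\alpha$ satisfy $F(u),F(\tilde u)\le\Lambda$ and $\|u-\tilde u\|<\delta_0$. Then $u^\tau=I(\tau,u,\tilde u)$ belongs to $\cC_\alpha$, and
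\[
F(u^\tau)\le F(u)+\tau\big(F(\tilde u)-F(u)+C_0\|u-\tilde u\|\big).
\]
\end{lemma}

\begin{proof}
Let $\gamma\circ\phi$ and $\gamma\circ\tilde\phi$ be the traces. The three-point condition gives $|\phi-\tilde\phi|\le2\pi/3$, so $|\phi-\tilde\phi|$ is small when $\delta_0$ is small. Hence $u^\tau$ has trace $\gamma\circ((1-\tau)\phi+\tau\tilde\phi)$ and lies in $\cC_\alpha$.

The function $I(\tau,y,y')-(1-\tau)y-\tau y'$ vanishes at $\tau=0$ and vanishes to second order on $\{y=y'\}$. With $\delta=\|u-\tilde u\|$ we obtain $|u^\tau-u|\le C\tau\delta$ and
\[
\nabla u^\tau=(1-\tau)\nabla u+\tau\nabla\tilde u+O(\tau\delta)\big(|\nabla u|+|\nabla\tilde u|\big).
\]
Measure each gradient with $G_s$ at its own base point, and put $a=|\nabla u|$ and $\tilde a=|\nabla\tilde u|$. Then
\[
|\nabla u^\tau|\le(1-\tau)a+\tau\tilde a+C\tau\delta(a+\tilde a).
\]
The function $h(x)=\frac12((1+x^2)^\alpha-1)$ is convex and increasing for $x\ge0$. It satisfies $xh'(x)\le4h(x)$ and $h(2x)\le16h(x)$. Therefore
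\[
h(|\nabla u^\tau|)\le(1-\tau)h(a)+\tau h(\tilde a)+C\tau\delta\big(h(a)+h(\tilde a)\big).
\]
Integrating over $D$ gives the inequality.
\end{proof}

From now on $(\alpha,s)$ is so close to $(1,0)$ that $c=c(\alpha,s)$ satisfies $\max_iF(v_i)<c<\Lambda$. This is possible by Lemma \ref{L:level}. A smooth vector field on $\oD$ is \emph{normalized} if it is tangent to $\partial D$ and vanishes at the cube roots of unity. The flow of such a field preserves $\cC_\alpha$.

\begin{prop}\label{P:critical}
There is $u=u_{\alpha,s}\in\cC_\alpha$ with $F(u)=c$ such that:
\begin{itemize}
\item[(a)] $\frac d{d\tau}\big|_{\tau=0}F(u+\tau\varphi)=0$ for all $\varphi\in C_c^\infty(D,\R^m)$;
\item[(b)] $\frac d{d\tau}\big|_{\tau=0}F(u\circ\psi_\tau)=0$ for the flow $\psi_\tau$ of every normalized vector field;
\item[(c)] $c\le F(\tilde u)+C_0\|u-\tilde u\|$ whenever $\tilde u\in\cC_\alpha$, $F(\tilde u)\le\Lambda$ and $\|u-\tilde u\|<\delta_0$;
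\item[(d)] for every $\eps>0$ there is a path with $\max F<c+\eps$ that passes within distance $\eps$ of $u$ in the supremum norm.
\end{itemize}
\end{prop}

\begin{proof}
Take paths $\omega_n$ with $\max F\circ\omega_n\to c$. Let $\cK$ be the set of uniform limits of sequences $\omega_{n_j}(t_j)$ with $n_j\to\infty$ and $F(\omega_{n_j}(t_j))\to c$. It is nonempty and compact in the supremum norm. Each $u\in\cK$ satisfies (d) and $F(u)\le c$. If it also satisfies (c), then the choice $\tilde u=u$ gives $F(u)=c$. Suppose, for a contradiction, that every $u\in\cK$ violates one of (a), (b), (c).

\textbf{Local deformations.}
For $u\in\cK$ and $\rho>0$ put
\[
O=\{u'\in\cC_\alpha:\ \|u'-u\|<3\rho,\ |F(u')-c|<\rho\}.
\]
We claim that for small $\rho$ there are $\mu,\tau_0>0$ and a continuous map $H:O\times[0,\tau_0]\to\cC_\alpha$ with
\[
H(u',0)=u',\qquad F(H(u',\tau))\le F(u')-\mu\tau,
\]
and with $\|H(u',\tau)-u'\|\to0$ uniformly on $O$ as $\tau\to0$.

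If (c) fails for some $\tilde u$, take $H(u',\tau)=I(\tau,u',\tilde u)$ and use Lemma \ref{L:interpolation}. If (c) holds, then $F(u)=c$, so $O$ shrinks to $u$ in $W^{1,2\alpha}$ as $\rho\to0$. Take $H(u',\tau)=u'+\tau\varphi$ or $H(u',\tau)=u'\circ\psi_\tau$, choosing a variation with negative derivative at $u$. In both cases $\partial_\tau F(H(u',\tau))$ is jointly continuous in $(u',\tau)$; in the second case this is seen by changing variables. The uniform smallness of the displacement follows from the equicontinuity of $O$. This proves the claim.

\textbf{A global deformation.}
Choose $u_1,\dots,u_l\in\cK$, with data $\rho_i,\mu_i,O_i,H_i$, so that the sets $B_i=\{\|u'-u_i\|<\rho_i\}$ cover $\cK$. Take $\eps>0$ with $2\eps<\min_i\rho_i$ and $c-2\eps>\max_iF(v_i)$. By the definition of $\cK$, after decreasing $\eps$ we may assume that, for large $n$, every point of $\omega_n$ with $F\ge c-\eps$ lies in some $B_i$.

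Let $\chi_i:\cC_\alpha\to[0,1]$ be continuous, supported in $O_i\cap\{F\ge c-2\eps\}$, and equal to $1$ where $\|u'-u_i\|\le2\rho_i$ and $|F(u')-c|\le\eps$. Put $T_i(u')=H_i(u',\tau\chi_i(u'))$ on $O_i$ and $T_i(u')=u'$ elsewhere. Here $\tau>0$ is fixed so small that each $T_i$ moves points by less than $l^{-1}\min_i\rho_i$ in the supremum norm. The composition $T=T_l\circ\dots\circ T_1$ is continuous, fixes $v_0$ and $v_1$, and does not increase $F$.

Follow a point of $\omega_n$, with $n$ large, through these $l$ steps. Either its energy is below $c-\eps$ at some stage, or it starts in some $B_i$ and has $\chi_i=1$ at the $i$th step, where it loses $\mu_i\tau$. Hence
\[
\max F\circ T\circ\omega_n\le\max\big\{c-\eps,\ \max F\circ\omega_n-\tau\min_i\mu_i\big\}<c
\]
for large $n$, which contradicts the definition of $c$.
\end{proof}

\subsection{Passing to the limit}

We first let $\alpha\to1$ with $s>0$ fixed, and write $u_\alpha=u_{\alpha,s}$. By (a) and \cite[Proposition 2.3]{SU}, $u_\alpha$ is smooth in $D$ when $\alpha$ is near $1$. With $a_\alpha=\alpha(1+|\nabla u_\alpha|^2)^{\alpha-1}$, its equation and Theorem \ref{T:extension}(1) give $\dv(a_\alpha\nabla|u_\alpha|^2)\ge0$. Hence $|u_\alpha|\le r_0$.

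The equation also shows that the tension field of $u_\alpha$ is bounded by $C(\alpha-1)(|\nabla^2u_\alpha|+|\nabla u_\alpha|^2)$, an inequality that is invariant under dilations of the domain. For $\alpha$ near $1$, a gradient bound on a disk therefore gives a $W^{2,4}$ bound on a smaller disk, and subconvergence there in $C^1$ to a harmonic map. It follows that
\begin{equation}\label{E:gradient}
(1-|x|)\,|\nabla u_\alpha|(x)\le C(s)\qquad\text{for $\alpha$ near $1$.}
\end{equation}
Otherwise the usual choice of points and rescaling would produce a nonconstant bounded harmonic map $w:\mathbf C\to(\R^m,G_s)$. Then $|w|^2$ would be bounded and subharmonic on $\mathbf C$, hence constant, and strict convexity would give $dw=0$.

\begin{lemma}\label{L:uniform}
Let $u_j\in\cC\cap C^0(\oD)$ have bounded energy and $|u_j|\le r_0$. Assume one of the following:
\begin{itemize}
\item[(A)] $u_j=u_{\alpha_j,s}$, with $s>0$ fixed and $\alpha_j\to1$;
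\item[(B)] $u_j$ is conformal and harmonic for $G_{s_j}$, with $s_j\to0$.
\end{itemize}
Then a subsequence converges weakly to a map $u\in\cC\cap C^0(\oD)$ that is harmonic for the limiting metric. In case {\rm(A)} the convergence is uniform on $\oD$ and $C^1$ on compact subsets of $D$. In case {\rm(B)} the limit is conformal, and either the convergence is uniform on $\oD$, or a minimal sphere $w$ in $(\R^m,G)$ meets $u(\oD)$ and satisfies $E_G(u)+E_G(w)\le\limsup_jE_G(u_j)$.
\end{lemma}

\begin{proof}
By (F4) we may assume that the traces converge uniformly, so the weak limit $u$ belongs to $\cC$. The statements about the interior follow from \eqref{E:gradient} in case (A) and from (F1) in case (B). By (F4), $u$ is continuous on $\oD$.

Suppose that the convergence is not uniform. After passing to a subsequence, there are $x_j\in D$ with $x_j\to x\in\oD$ and $|u_j(x_j)-u(x)|\ge\delta>0$. Put
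\[
M_j(z)=\frac{z+x_j}{1+\bar x_jz},\qquad w_j=u_j\circ M_j .
\]
A subsequence of $w_j$ converges weakly to a harmonic map $w_\infty$. In case (A) this convergence is $C^1$ on compact subsets of $D$, by the scale-invariant estimates above. In case (B) it is described by (F1).

If $x\in D$, then $w_\infty(0)=u(x)$. If $x\in\partial D$, then $M_j\to x$ pointwise on $\oD\setminus\{-x\}$. So $w_\infty$ has the constant trace $u(x)$, and $w_\infty\equiv u(x)$ by (F4). In either situation $w_j(0)$ does not converge to $w_\infty(0)=u(x)$. This is impossible in case (A). In case (B) it means that the energy of $w_j$ has an atom at $0$, and Theorem \ref{T:neck} gives a minimal sphere $w$ through $u(x)$. The mass of this atom is part of the atom that the energy of $u_j$ develops at $x$, which proves the energy inequality.
\end{proof}

\begin{lemma}\label{L:hopf}
In case {\rm(A)} of Lemma \ref{L:uniform}, the limit is conformal.
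\end{lemma}

\begin{proof}
Regard a normalized vector field $\xi$ as a complex function. Property (b) reads
\begin{equation}\label{E:stationary}
\int_D4a_\alpha\re\big(\langle\partial_zu_\alpha,\partial_zu_\alpha\rangle\,\partial_{\bar z}\xi\big)+e_\alpha\dv\xi=0 ,
\end{equation}
where the metric is extended complex bilinearly and
\[
2e_\alpha=a_\alpha|\nabla u_\alpha|^2-(1+|\nabla u_\alpha|^2)^\alpha+1\in\big[0,\,(\alpha-1)(1+|\nabla u_\alpha|^2)^\alpha\big].
\]
In particular $\int_De_\alpha\to0$.

Every $\varphi\in C_c^\infty(D,\mathbf C)$ equals $\partial_{\bar z}\xi$ for some normalized $\xi$. To see this, start from the Cauchy transform $\xi_0$ of $\varphi$. Subtract $zh(z)$, where $h$ is holomorphic with $\re h=\re(\bar z\xi_0)$ on $\partial D$. Then subtract the infinitesimal M\"obius transformation with the same values at the three points. For this $\xi$, the first integrand in \eqref{E:stationary} has compact support in $D$. Letting $\alpha_j\to1$ gives $\re\int_D\langle\partial_zu,\partial_zu\rangle\varphi=0$. Hence $\langle\partial_zu,\partial_zu\rangle=0$.
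\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main3}]
Let $s_j\to0$ be positive. By Lemmas \ref{L:uniform} and \ref{L:hopf}, for each large $j$ a sequence of the maps $u_{\alpha,s_j}$ converges uniformly to a conformal $G_{s_j}$-harmonic map $u_j\in\cC$. Choose $\alpha_j\to1$ with $\|u_{\alpha_j,s_j}-u_j\|\to0$, and write $F_j=F_{\alpha_j,s_j}$ and $c_j=c(\alpha_j,s_j)$. By Lemma \ref{L:level}, $\limsup_jE_G(u_j)\le2A_0+A_1$.

Apply case (B) of Lemma \ref{L:uniform}. The limit $u$ is smooth on $\oD$ by (F4), and it lies in $\cN$ by Theorem \ref{T:extension}(3). So $u$ is a minimal disk in $\cN$ spanning $\Gamma$, of area at most $2A_0+A_1$. If the lemma yields a sphere, that sphere also lies in $\cN$, and we have alternative (2).

Otherwise $u_{\alpha_j,s_j}\to u$ uniformly. Since $u$ is smooth, $F_j(u)\to E(u)<\Lambda$. Property (c) with $\tilde u=u$ gives $\limsup_jc_j\le E(u)$, and lower semicontinuity gives $E(u)\le\liminf_jc_j$. Thus $c_j\to E(u)$, and $E(u)\ge A_1+\eta_0$ by Lemma \ref{L:level}.

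It remains to show that $u$ is not strictly minimizing. By (d) there are paths with $\max F_j<c_j+1/j$ containing points $z_j$ that converge uniformly to $u$. As $\limsup_jE_G(z_j)\le E(u)$, we have $z_j\to u$ in $W^{1,2}$. Since $u\ne v_1$, for each small $\rho$ and all large $j$ these paths cross the $W^{1,2}$-sphere of radius $\rho$ about $u$. If $u$ were strictly minimizing, Lemma \ref{L:barrier} would give $\lim_jc_j>E(u)$, a contradiction. This proves alternative (1).

For the last assertion, note that if $u\in\{v_0,v_1\}$, then (2) holds with $\area(w)\le A_0+A_1$.
\end{proof}

\section{Generic metrics and discussions}\label{S:discussion}

\begin{proof}[Proof of Corollary \ref{C:generic}]
By Moore's bumpy metric theorem \cite[Theorem 5.1.1]{Mo}, for a generic metric on a closed manifold of dimension at least three, each prime minimal sphere is nondegenerate modulo reparametrization. So there are only countably many of them, and every minimal sphere has the same image as one of them. This is the only property of the metric that we use. Below, a generic embedding is one in a residual subset for the $C^\infty$ topology.

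If $\dim\Gamma+2<n$, the embeddings of $\Gamma$ that miss a given sphere form an open dense set. Part (1) therefore follows from Theorem \ref{T:main2}.

For (2), we show that for a generic curve no strictly stable immersed spanning disk meets a minimal sphere. By the implicit function theorem, such a disk persists, locally uniquely and smoothly, when the curve is perturbed. By second countability, countably many of these local branches $\gamma\mapsto v_\gamma$ contain all such disks. Fix a branch and a minimal sphere $w$. The set of curves $\gamma$ for which $v_\gamma$ meets $w$ is closed in the domain of the branch. We must check that it has empty interior.

Varying $\gamma$ produces normal Jacobi fields along $v_\gamma$ with arbitrary boundary values. Their values at any $x\in\oD$ span the normal space. This is clear for $x\in\partial D$. For $x\in D$, suppose that a normal vector $\zeta\ne0$ is orthogonal to all these values. Let $Z$ solve $JZ=\zeta\delta_x$ with zero boundary values, where $J$ is the Jacobi operator. Green's formula shows that $\nabla_\nu Z=0$ on $\partial D$. Unique continuation then gives $Z=0$, which is absurd.

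By compactness there is a finite-dimensional family $\gamma_\lambda$ through $\gamma$ for which $(\lambda,x)\mapsto v_{\gamma_\lambda}(x)$ is a submersion. By Sard's theorem $v_{\gamma_\lambda}$ is transverse to $w$ for almost every $\lambda$. Since $n\ge5$, this means that they are disjoint.

Now let $\gamma$ be generic, and let $v_0$ and $v_1$ be strictly stable immersed disks spanning it. They are strictly minimizing by Lemma \ref{L:stable}, so Theorem \ref{T:main3} gives a disk $u$. If $u$ were a strictly stable immersion, it would be strictly minimizing and disjoint from all minimal spheres. This contradicts both alternatives.
\end{proof}

\subsection*{Sharpness of Theorem \ref{T:main1}}
In the product $S^{n-1}\times\R$ there is no minimal disk with free boundary on a slice. Indeed, the height function is harmonic, so such a disk lies in the slice. Then $\partial_\nu u=0$, the boundary values are constant by conformality, and $u$ is constant by (F4). Thus the theorem fails for the weakly convex manifold $S^{n-1}\times[0,1]$.

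Next give the $n$-ball a metric that equals $dt^2+e^{2\eps t}g_{S^{n-1}}$ on a collar $S^{n-1}\times[-L,0]$. The boundary is a strictly convex unit sphere. If $L$ is large and $\eps$ is small, then by (F2) the minimal disks with free boundary and area at most $4\pi$ stay in the collar. Suppose that, as $\eps\to0$, there were such disks of area at most $4\pi-\delta$. Theorem \ref{T:compactness} would give, in $S^{n-1}\times\R$, a minimal disk with free boundary on a slice or a minimal sphere of area less than $4\pi$. Neither exists, so the constant $4\pi$ is optimal.

Finally, consider $T^{n-1}\times[-1,1]$ with the metric $dt^2+\cosh^2t\,|dx|^2$. Its boundary is strictly convex and aspherical. Lift a minimal disk with free boundary to the universal cover, and test its equation with the field $\sum_ix_i\partial_{x_i}$. This gives $\int_D\cosh^2t\,|\nabla x|^2=0$. So the map has rank at most one and, being conformal, is constant. Hence there is no such disk.

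\subsection*{Sharpness of Theorem \ref{T:main3}}
Let $\Gamma$ be the equator of the unit sphere $S^2$. The two hemispheres have area $2\pi$, and they are strictly minimizing because the area form calibrates them. Any other minimal disk spanning $\Gamma$ is holomorphic or antiholomorphic. It covers one hemisphere $d\ge1$ times and the other $d+1$ times, so its area is at least $6\pi$. A minimal sphere has area at least $4\pi$. Thus neither alternative holds with a bound below $6\pi=2A_0+A_1$.

\subsection*{A remaining question}
We do not know whether alternative (2) of Theorem \ref{T:main3} can be removed for every metric. A sphere that crosses a disk can be glued to it by a small neck, and our method does not exclude such a configuration as the mountain pass.

\section{Appendix}

\begin{lemma}\label{L:barrier}
Let $(\R^m,G)$ be a convex extension of $\cN$, and let $v\in\cC(\cN)$ be a strictly minimizing disk. For all sufficiently small $\rho>0$,
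\[
\inf\big\{E_G(u):\ u\in\cC(\R^m),\ \|u-v\|_{W^{1,2}}=\rho\big\}>E(v).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{T:extension}(4), $v$ is also strictly minimizing in $\cC(\R^m)$. We first show that it is a strict local minimum there for the $W^{1,2}$ norm. Suppose that $u_j\to v$ in $W^{1,2}$, with $u_j\ne v$ and $E_G(u_j)\le E(v)$. Fix a small $\delta>0$. Cut $D$ by horizontal and vertical lines into finitely many cells, on each of which $v$ has oscillation less than $\delta$. By Fubini's theorem and (F4), we can choose the lines and a subsequence so that $u_j\to v$ uniformly on the boundaries of the cells.

For each cell let $B$ be the closed geodesic ball of radius $2\delta$ about a value of $v$ on that cell. Let $\Pi:\R^m\to B$ be the retraction that, in geodesic polar coordinates, replaces a radius $r\ge2\delta$ by $\max\{3\delta-r/2,0\}$. For small $\delta$ it is strictly length decreasing outside $B$. Replace $u_j$ by $\Pi\circ u_j$ on each cell. For large $j$ this gives $\tilde u_j\in\cC(\R^m)$, everywhere within distance $4\delta$ of $v$, with $E_G(\tilde u_j)\le E_G(u_j)\le E(v)$. Hence $\tilde u_j=v$, and the energies are equal. On each cell the gradient of $u_j$ then vanishes almost everywhere on $\{u_j\notin B\}$. So $\dist(u_j,B)$ has zero gradient and zero trace. Thus $u_j=\tilde u_j=v$, a contradiction.

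Now let $\rho$ be smaller than the radius of a $W^{1,2}$-ball on which $v$ is the strict minimum. Suppose that $\|u_j-v\|_{W^{1,2}}=\rho$ and $\limsup_jE_G(u_j)\le E(v)$. By (F4), a subsequence converges weakly to some $u\in\cC(\R^m)$ with $\|u-v\|_{W^{1,2}}\le\rho$ and $E_G(u)\le E(v)$. Hence $u=v$ and $E_G(u_j)\to E(v)$. The convergence is then strong, which contradicts $\rho>0$.
\end{proof}

\begin{lemma}\label{L:stable}
A strictly stable immersed minimal disk $v$ spanning $\Gamma$ is strictly minimizing.
\end{lemma}

\begin{proof}
Extend $v$ to a local diffeomorphism $U\to\cN$, where $U$ is a neighborhood of the zero section in the normal bundle of a slightly larger disk, and pull back the metric. Then $\oD$ is an embedded strictly stable minimal disk in $U$. By White's theorem \cite{Wh}, after shrinking $U$, it is the unique integral current of least mass in its homology class in $U$.

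A map $u\in\cC(\cN)$ that is uniformly close to $v$ lifts to $U$. It defines there a current in this class whose mass is at most $\area(u)\le E(u)$. Thus $E(u)\ge E(v)$. Equality forces $u$ to be a conformal parametrization of the same disk, and then $u=v$ by the three-point condition.
\end{proof}

\end{document}
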